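\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\rind}{r_{\mathrm{ind}}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\sub}{\subseteq}

\title{\vspace{-1cm}Induced Ramsey numbers of hypercubes are polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the induced Ramsey number of the hypercube $Q_d$ is $2^{\Theta(d)}$, for any fixed number of colours. The previous bound was $2^{O(d^2)}$, and random host graphs can do no better. More generally, we obtain polynomial bounds for all subgraphs of Cartesian products of graphs of bounded degeneracy. We also show that induced and ordinary Ramsey numbers are polynomially related in every class of bounded chromatic number that has adjacency sketches of constant size.
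\end{abstract}

\section{Introduction}

The induced Ramsey number $\rind^k(H)$ is the least order of a graph $G$ in which every $k$-colouring of the edges produces a monochromatic copy of $H$ that is induced in $G$. Dropping the word `induced' gives the ordinary Ramsey number, which for $k=2$ we denote by $r(H)$. A basic problem is to understand how much larger the first number can be than the second.

In their work on long induced paths, Dragani\'c and Keevash~\cite{DK} singled out the conjecture of Erd\H{o}s that an exponential bound in $n$ holds for all graphs on $n$ vertices. This has since been proved by Arag\~ao, Campos, Dahia, Filipe and Marciano~\cite{ACDFM}; see \cite{Ax,Ne} for better constants. Thus in the worst case, asking for an induced copy has only a polynomial cost. It is natural to ask whether this holds graph by graph, that is, whether $\rind^k(H)\le r(H)^{O_k(1)}$.

For graphs of bounded degree, a polynomial bound was proved by {\L}uczak and R\"odl~\cite{LR}. Fox and Sudakov~\cite{FS} showed that $\rind^2(H)\le n^{O(D\log\chi(H))}$ if $H$ is $D$-degenerate, and Conlon, Fox and Zhao~\cite{CFZ} obtained $O_\Delta(n^{2\Delta+8})$ for maximum degree $\Delta$. These exponents grow with the degree. By contrast, Dragani\'c and Sudakov~\cite{DS} proved that $r(H)\le 2^{O(\Delta)}n$, so ordinary Ramsey numbers stay polynomial up to logarithmic degree.

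The standard test case of logarithmic degree is the hypercube $Q_d$. Burr and Erd\H{o}s~\cite{BE} asked about its Ramsey number in 1975. Shi~\cite{Shi} proved a polynomial bound, and a linear bound is given in the recent preprint~\cite{OAI}. For the induced problem, the best bound we know of is the quasipolynomial $2^{O(d^2)}$ that follows from~\cite{FS}. Our first result determines the order of the exponent.

\begin{thm}\label{thm:cube}
For every $k\ge2$ there is $C$ such that for all $d\ge 1$, writing $n=2^d$, we have
\[ n^{3/2}/4\le \rind^k(Q_d)\le n^C. \]
\end{thm}

The new part is the upper bound. The lower bound is a case of the inequality
\begin{equation}\label{eq:lower}
\rind^2(H)\ge (n/\mathrm e)\,2^{(e(H)-1)/n},
\end{equation}
valid for all $n$-vertex graphs \cite[Lemma 5]{Ax}. Theorem~\ref{thm:cube} cannot be proved with a binomial random host. Indeed, for every $p$ the expected number of induced copies of $Q_d$ in $G(N,p)$ is at most $\big(N(d/(n-1))^{d/2}\big)^n$, so even one copy requires $N=2^{\Omega(d^2)}$.

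Our next result shows that the symmetry of the cube plays no role. Recall that the vertices of a Cartesian product of graphs are tuples with one entry from each factor. Two tuples are adjacent if they differ in exactly one coordinate and their entries there are adjacent.

\begin{thm}\label{thm:products}
For all $a\ge1$ and $k\ge 2$ there is $C$ such that the following holds. If $H$ has $n\ge2$ vertices and is a subgraph of a Cartesian product of any number of $a$-degenerate graphs, then $\rind^k(H)\le n^C$.
\end{thm}

Here $H$ need not be induced in the product, and its degrees are unrestricted. So one exponent works for all subgraphs of all grids, in every dimension. The case of a single factor recovers the polynomial bounds of \cite{FS,LR}, with a worse exponent.

The property of products that we use comes from communication complexity (see Harms, Wild and Zamaraev~\cite{HWZ}). A \emph{$c$-sketch} of a graph $H$ consists of a symmetric relation $\sim$ on $[c]$ and a random map $\lambda:V(H)\to[c]$ with the following property. For distinct vertices $u,v$, the probability that $\lambda(u)\sim\lambda(v)$ is at least $2/3$ if $uv$ is an edge, and at most $1/3$ otherwise.

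\begin{thm}\label{thm:sketch}
For all $c\ge1$ and $k\ge2$ there is $C$ such that the following holds. Let $H\sub H^+$ be graphs on the same $n\ge2$ vertices, where $H^+$ has a $c$-sketch. Let $D$ be a positive integer, and suppose that either
\begin{enumerate}[label=(\alph*),nosep]
\item $H^+$ has maximum degree at most $D$, or
\item $H^+$ is $D$-degenerate and $\chi(H)\le c$.
\end{enumerate}
Then $\rind^k(H)\le(2^Dn)^C$. In particular, if $H$ has a $c$-sketch and $\chi(H)\le c$, then $\rind^k(H)\le r(H)^{4C}$.
\end{thm}

We have not been able to remove the assumption of a sketch, so the question of a polynomial relation for all graphs is not settled here. Our exponents are large, and we say nothing about whether bounded degree forces a linear bound (see~\cite{GH,HS}).

We now turn to the main result, from which the theorems above are deduced. As in~\cite{DK}, it takes a pair of graphs $G'\sub G$ and finds a copy of $H$ in $G'$ that is induced in $G$. The mechanism is different: the argument of~\cite{DK} avoids unwanted edges through local sparsity, whereas our host is dense. We need two definitions.

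A \emph{$\beta$-scattering} of a graph on a finite set $T$ of \emph{types} consists of a symmetric set $F\sub T\times T$ of \emph{forbidden pairs}, with $|F|\le|T|^{2-\beta}$, and jointly distributed random types $t_v$, one for each vertex, such that:
\begin{itemize}[nosep]
\item each $t_v$ is uniform on $T$;
\item if $uv$ is an edge, then $t_u$ and $t_v$ are independent;
\item if $u\ne v$ are not adjacent, then always $(t_u,t_v)\in F$.
\end{itemize}
For a matching, this is a fractional form of the nearly complete graphs decomposable into induced matchings that were constructed by Alon, Moitra and Sudakov~\cite{AMS}.

Next, let $H\sub H^+$ have the same vertex set and let $G'$ have $N$ vertices. In the \emph{$\delta$-game}, Builder first fixes a family $\U$ of at most $1/\delta$ subsets of $V(G')$. In each turn he names an unembedded vertex $v$ of $H$ and a set $U\in\U$, subject to two rules:
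\begin{itemize}[nosep]
\item at most $\log_2(1/\delta)$ of the $H^+$-neighbours of $v$ are already embedded;
\item at least $\delta N$ vertices of $U$ are adjacent in $G'$ to the images of all embedded $H$-neighbours of $v$.
\end{itemize}
His opponent then embeds $v$ at any one of these vertices. Builder wins if he can keep moving until every vertex is embedded. A winning strategy is thus a robust greedy procedure for finding an \emph{ordinary} copy of $H$.

\begin{thm}\label{thm:main}
For every $\beta\in(0,1]$ there are $\gamma\in(0,1)$ and $N_0$ such that the following holds. Let $H\sub H^+$ be graphs on the same $n$ vertices, where $H^+$ has a $\beta$-scattering on $T$. Put $N=|T|^2$ and $\delta=N^{-\gamma}$, and suppose that $N\ge N_0$ and $n\le1/\delta$. Then there is a graph $G$ on $N$ vertices such that:
\begin{enumerate}[label=(\arabic*),nosep]
\item $G[S]$ has average degree at least $|S|/3$ whenever $|S|\ge\delta N$;
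\item every spanning subgraph $G'\sub G$ on which Builder wins the $\delta$-game contains a copy of $H$ that is induced in $G$.
\end{enumerate}
\end{thm}

To build $G$ we give every vertex many random types, and we never join two vertices that carry a forbidden pair. If each $v$ is embedded at a vertex of type $t_v$, then all non-edges of $H^+$ are respected. The work lies in showing that a greedy embedding survives this restriction, even though $G'$ is chosen after the types. We do this in Section~\ref{sec:host}, and derive the other theorems in Section~\ref{sec:applications}.

\medskip
\noindent\textbf{Notation.} For a probability measure $\nu$ we write $\nu(f)$ for the mean of a function $f$, and we identify sets with their indicator functions. The uniform measure on the vertex set $V$ of the host is $\mu$. Unless a distribution is specified, $\E_y$ and $\E_t$ are uniform averages over $V$ and $T$. For a set or list $S$ of vertices, $N'(S)$ is its common neighbourhood in $G'$.

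\section{The host graph and its analysis}\label{sec:host}

In this section we prove Theorem~\ref{thm:main}. Let $V$ be a set of size $N$, and put
\[ \ell=\lceil16/\beta\rceil,\qquad \gamma=\frac{\beta}{2000\ell},\qquad \alpha=\delta^{22\ell}=N^{-0.011\beta},\qquad M=\lceil N^{\beta/8}\rceil. \]
Asymptotic notation refers to $N\to\infty$ with $\beta$ fixed. Note that $N\ge M\ge\alpha^{-6}$.

There are too many graphs $G'$ for a union bound, so we approximate their neighbourhoods by functions with a short description. We use the weak regularity argument of Frieze and Kannan~\cite{FK}, in the bounded form of~\cite{TTV}. There will be a separate approximation for each turn of the game, and it will be tested against products of the approximations for later turns.

A \emph{model} consists of a non-empty family $\U$ of at most $1/\delta$ subsets of $V$, and functions $w_{j,y}:V\to[0,1]$ for $j\in[n]$ and $y\in V$, built as follows. For $0\le j\le n$ write
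\[ \Pi_j=\Big\{1_U\prod_{i\in I}w_{i,y_i}\ :\ U\in\U,\ I\sub\{j+1,\dots,n\},\ y_i\in V\Big\}, \]
and let $\Pi_j^*$ consist of the products of $2\ell$ members of $\Pi_j$, with repetition allowed, and their negatives. For $j=n,n-1,\dots,1$ in turn, the functions $w_{j,y}$ start at $0$ and undergo at most $\alpha^{-2}$ \emph{updates}. In an update we choose one function $f:V\to\{-1,1\}$ and some $\pi_y\in\Pi_j^*$ for each $y$. We then replace every $w_{j,y}$ by $w_{j,y}+\alpha f\pi_y$, truncated to $[0,1]$. This makes sense because $\Pi_j$ only involves functions with index larger than $j$.

Given a model, call a system $g=(g_y)_{y\in V}$ of functions $V\to[-1,1]$ \emph{$j$-small} if
\begin{equation}\label{eq:small}
\E_y\max_{\pi\in\Pi_j^*}\mu(fg_y\pi)\le\alpha\qquad\text{for all }f:V\to[-1,1].
\end{equation}
The left side is convex in $f$, so it suffices to check functions with values $\pm1$.

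\begin{lem}\label{lem:models}
There are $\exp(o(N\alpha^{-3}))$ models. Moreover, let $G'$ be any graph on $V$, and let $r_y$ be the indicator of the neighbourhood of $y$ in $G'$. Then every $\U$ as above belongs to a model in which $g^j=(r_y-w_{j,y})_{y\in V}$ is $j$-small for all $j\in[n]$.
\end{lem}

\begin{proof}
We have $|\Pi_j|\le\delta^{-1}(N+1)^n\le N^{3n}$ and $|\Pi_j^*|\le2N^{6\ell n}$. So each update can be chosen in at most $(4N^{6\ell n})^N$ ways. The logarithm of the number of models is therefore $O(N/\delta+Nn^2\alpha^{-2}\log N)$. This is $o(N\alpha^{-3})$, as $n\le1/\delta$.

For the second statement, take $j=n,\dots,1$ in turn. While \eqref{eq:small} fails for $g^j$, update using a violating $f$ with values $\pm1$ and the maximisers $\pi_y$. Truncation does not increase the distance to $r_y$, and
\[ \E_y\,\mu\big((g^j_y-\alpha f\pi_y)^2\big)\le \E_y\,\mu\big((g^j_y)^2\big)-2\alpha^2+\alpha^2. \]
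Thus $\E_y\,\mu((g_y^j)^2)$, which lies in $[0,1]$, drops by at least $\alpha^2$. Hence there are at most $\alpha^{-2}$ updates.
\end{proof}

The host is built from two random objects. The first is a uniformly random symmetric $\{0,1\}$-matrix indexed by $V$, whose rows we denote by $z_y$. The second is a list of independent maps $\tau_1,\dots,\tau_M:V\to T$, each uniform among the maps taking every value exactly $N/|T|$ times. For $t\in T$ define a probability measure on $V$ by
\[ \mu_t(x)=\frac{|T|}{MN}\,|\{i:\tau_i(x)=t\}|. \]
Its atoms have mass at most $|T|/N=1/|T|$. Choosing $t$ uniformly and then $y$ from $\mu_t$ gives the same joint law as choosing $y\in V$ and $i\in[M]$ uniformly and setting $t=\tau_i(y)$. Alternating these two steps from a uniform vertex defines a stationary random walk $y_0,s_1,y_1,s_2,y_2,\dots$ between vertices and types.

\begin{lem}\label{lem:random}
With high probability the following hold for all models and all $j\in[n]$.
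\begin{enumerate}[label=(\Alph*)]
\item\label{p:z} The system $z^\circ=(z_y-\frac12)_{y\in V}$ is $j$-small. Also $\sum_{x,y\in S}z_y(x)\le|S|^2/2+\alpha N^2$ for all $S\sub V$.
\item\label{p:sample} We have $\E_t\max_{\phi\in\Phi}|\mu_t(\phi)-\mu(\phi)|\le\alpha$ for $\Phi=\Pi_0$. The same holds for $\Phi=\{\psi\psi'\pi\pi':\pi,\pi'\in\Pi_j\}$, whenever each of $\psi,\psi'$ is obtained from a $\{0,1\}$-valued function by subtracting $\frac12$ or some $w_{j,y}$.
\item\label{p:mix} In the random walk, $(y_0,y_\ell)$ takes each value with probability at most $2/N^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For \ref{p:z}, fix $\phi:V^2\to[-1,1]$. By Hoeffding's inequality, $\sum_{x,y}(z_y(x)-\frac12)\phi(x,y)$ exceeds $\alpha N^2$ with probability at most $\exp(-\alpha^2N^2/2)$. We need this for $\phi=1_{S\times S}$, and for $\phi(x,y)=f(x)\pi_y(x)$ with $f:V\to\{-1,1\}$ and $\pi_y\in\Pi_j^*$. By Lemma~\ref{lem:models} there are $\exp(o(N\alpha^{-3}))$ such functions, so a union bound applies.

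For \ref{p:sample}, fix a function $\phi_t:V\to[-1,1]$ for each $t\in T$. The sum
\[ MN\,\E_t\,\mu_t(\phi_t)=\sum_{i\in[M]}\sum_{x\in V}\phi_{\tau_i(x)}(x) \]
has expectation $MN\,\E_t\,\mu(\phi_t)$. Swapping two values of one $\tau_i$ changes it by at most $4$, so revealing the $MN$ values one at a time gives a martingale with differences at most $4$. By Azuma's inequality, $\E_t(\mu_t(\phi_t)-\mu(\phi_t))>\alpha$ with probability at most $\exp(-\alpha^2MN/32)\le\exp(-N\alpha^{-4}/32)$. There are $\exp(o(N\alpha^{-3}))$ families $\Phi$ in the statement. For each there are at most $(2N^{6n})^{|T|}$ ways to choose all $\phi_t\in\pm\Phi$. Again a union bound applies.

For \ref{p:mix} we use the matrix Bernstein inequality \cite[Theorem 1.6]{Tr} in the following form. A sum of $M$ independent mean-zero $d_1\times d_2$ matrices, each of operator norm at most $1$, has norm at least $u$ with probability at most $(d_1+d_2)\exp(-u^2/(2M+2u/3))$.

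Give $V$ and $T$ their uniform measures. Let $A_i:L^2(V)\to L^2(T)$ average over the fibres of $\tau_i$, and let $A=\frac1M\sum_iA_i$, so that $(Af)(t)=\mu_t(f)$. On functions of mean zero, each $A_i$ has norm at most $1$ and expectation $0$. Taking $u=M^{3/4}$, we see that with high probability $A$ has norm at most $M^{-1/4}$ on these functions. The chain $y_0,y_1,\dots$ has transition operator $A^*A$. Hence its $\ell$-step transition probabilities are at most $1/N+M^{-\ell/2}\le2/N$.
\end{proof}

Fix an outcome satisfying Lemma~\ref{lem:random}. The host $G$ is the graph on $V$ in which distinct $x,y$ are adjacent if and only if
\[ z_y(x)=0\qquad\text{and}\qquad(\tau_i(x),\tau_{i'}(y))\notin F\ \text{ for all }i,i'\in[M]. \]

The next lemma is the key step. It says that a small system remains small when one or both of its variables are restricted to random types. For a system $g$, a probability measure $\nu$ on $V$ and a type $t$, put
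\[ \err_j(g;\nu,t)=\max_{f:V\to[-1,1]}\ \E_{y\sim\mu_t}\max_{\pi\in\Pi_j}|\nu(fg_y\pi)|. \]
The difficulty is that the maximising $f$ and $\pi$ depend on $t$. We link the choices for different types along the random walk, which is why $\Pi_j^*$ contains longer products.

\begin{lem}\label{lem:inherit}
Let $G'$ and the model be as in Lemma~\ref{lem:models}, let $j\in[n]$, and let $g$ be $g^j$ or $z^\circ$. Then for independent uniform types $s,t$ we have
\[ \E_t\err_j(g;\mu,t)^2\le2\delta^{22}\qquad\text{and}\qquad\E_{s,t}\err_j(g;\mu_s,t)^2\le3\delta^{22}. \]
\end{lem}

\begin{proof}
Let $\sigma(\nu,t)$ be the maximum, over all choices of $\pi_y\in\pm\Pi_j$ for $y\in V$, of
\[ \nu\big((\E_{y\sim\mu_t}g_y\pi_y)^2\big)=\E_{y,y'\sim\mu_t}\,\nu(g_yg_{y'}\pi_y\pi_{y'}). \]
By Cauchy--Schwarz, $\err_j(g;\nu,t)^2\le\sigma(\nu,t)$.

For each $t$, let $(\pi_{t,y})_{y\in V}$ attain $\sigma(\mu,t)$. Define $K:L^2(V\times V)\to L^2(T\times V)$ by
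\[ (Kh)(t,x)=\E_{y\sim\mu_t}\,\pi_{t,y}(x)h(y,x). \]
View $g$ as the function $(y,x)\mapsto g_y(x)$. Then $\|g\|\le1$ and $\E_t\,\sigma(\mu,t)=\langle g,K^*Kg\rangle$. As $K^*K$ is positive semidefinite, the spectral theorem and Jensen's inequality give
\[ \big(\E_t\,\sigma(\mu,t)\big)^\ell\le\langle g,(K^*K)^\ell g\rangle=\E\,\mu\Big(g_{y_0}g_{y_\ell}\prod_{i=1}^\ell\pi_{s_i,y_{i-1}}\pi_{s_i,y_i}\Big), \]
where the last expectation is over the random walk. The product over $i$ belongs to $\Pi_j^*$. The quantity $\max_{\pi\in\Pi_j^*}\mu(g_yg_{y'}\pi)$ is non-negative, so by \ref{p:mix} the right side is at most
\[ 2\,\E_{y'}\E_y\max_{\pi\in\Pi_j^*}\mu(g_{y'}g_y\pi)\le2\alpha. \]
Here we used \eqref{eq:small} with $f=g_{y'}$. Hence $\E_t\,\sigma(\mu,t)\le(2\alpha)^{1/\ell}\le2\delta^{22}$, which gives the first bound.

For the second, note that
\[ \sigma(\mu_s,t)\le\sigma(\mu,t)+\E_{y,y'\sim\mu_t}\max_{\pi,\pi'\in\Pi_j}\big|(\mu_s-\mu)(g_yg_{y'}\pi\pi')\big|. \]
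For any fixed $y,y'$, the average over $s$ of the last maximum is at most $\alpha$ by \ref{p:sample}. Since $s$ is independent of $t$, we get $\E_{s,t}\,\sigma(\mu_s,t)\le2\delta^{22}+\alpha\le3\delta^{22}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1), the number of ordered pairs of vertices that carry a forbidden pair of types is at most $M^2|F|(N/|T|)^2\le4N^{2-\beta/4}\le\alpha N^2$. So by \ref{p:z}, if $|S|\ge\delta N$ then the degree sum of $G[S]$ is at least $|S|^2/2-|S|-2\alpha N^2\ge|S|^2/3$.

For (2), fix a winning strategy for Builder on $G'$, with family $\U$, and take the model given by Lemma~\ref{lem:models}. We first choose the types. Sample $(t_v)$ from the scattering, and consider the sum of the following quantities:
\begin{itemize}[nosep]
\item $\max_{\pi\in\Pi_0}|\mu_{t_v}(\pi)-\mu(\pi)|$, for each vertex $v$;
\item $\err_j(g^j;\mu,t_u)^2$, $\err_j(g^j;\mu_{t_v},t_u)^2$ and $\err_j(z^\circ;\mu_{t_v},t_u)^2$, for each $j\in[n]$ and each ordered pair $(u,v)$ with $uv\in E(H^+)$.
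\end{itemize}
Adjacent vertices have independent uniform types. So by \ref{p:sample} and Lemma~\ref{lem:inherit}, the sum has expectation at most $n\alpha+8n^3\delta^{22}\le\delta^{18}$. Fix an outcome in which it is at most $\delta^{18}$. Then each $\err_j$ listed above is at most $\delta^9$, and
\begin{equation}\label{eq:modelsample}
|\mu_{t_v}(\pi)-\mu(\pi)|\le\delta^{18}\qquad\text{for all }v\in V(H)\text{ and }\pi\in\Pi_0.
\end{equation}

We now play as Builder's opponent, and write $y_j$ for the image chosen in turn $j$. At any moment, for an unembedded vertex $v$, let $I_v$ be the set of past turns in which an $H$-neighbour of $v$ was embedded. Let $J_v$ be the set of past turns in which one of its other $H^+$-neighbours was embedded. Put
\[ f_v=\prod_{i\in I_v}r_{y_i}\qquad\text{and}\qquad f_v^+=f_v\prod_{i\in J_v}z_{y_i}. \]

Suppose that in turn $j$ Builder names $u$ and $U$. Call $y\in V$ \emph{safe} if, for every unembedded $v$ and every $\pi\in\Pi_j$,
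\begin{align}
|\mu(f_v\,g^j_y\,\pi)|\le\delta^4\ \text{ and }\ |\mu_{t_v}(f_v^+g^j_y\,\pi)|&\le\delta^4&&\text{if }uv\in E(H),\label{eq:safe1}\\
|\mu_{t_v}(f_v^+z^\circ_y\,\pi)|&\le\delta^4&&\text{if }uv\in E(H^+)\setminus E(H).\label{eq:safe2}
\end{align}
By Markov's inequality and the choice of types, the unsafe vertices have $\mu_{t_u}$-measure at most $2n\delta^5\le2\delta^4$. The vertices already used have measure at most $n/|T|\le\delta^4$. We claim that if all earlier choices were safe, then
\begin{equation}\label{eq:room}
\mu_{t_u}(1_Uf_u^+)\ge\delta^2-2\delta^3.
\end{equation}
As this exceeds $3\delta^4$, we can then choose an unused safe vertex $y_j\in U$ with $f_u^+(y_j)=1$ and $\mu_{t_u}(y_j)>0$. This is a legal move in the game.

To prove \eqref{eq:room}, put $(a_i,b_i)=(r_{y_i},w_{i,y_i})$ for $i\in I_u$, and $(a_i,b_i)=(z_{y_i},\frac12)$ for $i\in J_u$. Let $\pi_0=1_U\prod_{i\in I_u}w_{i,y_i}\in\Pi_0$. With all indices ranging over $I_u\cup J_u$, we have
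\[ 1_Uf_u^+-2^{-|J_u|}\pi_0=\sum_i\Big(\prod_{l<i}a_l\Big)(a_i-b_i)\Big(1_U\prod_{l>i}b_l\Big). \]
In the $i$th term, the first factor is $f_u^+$ as it stood at the start of turn $i$. The last factor is a member of $\Pi_i$ times a scalar in $(0,1]$. As $y_i$ was safe, \eqref{eq:safe1} and \eqref{eq:safe2} give
\[ \big|\mu_{t_u}(1_Uf_u^+)-2^{-|J_u|}\mu_{t_u}(\pi_0)\big|\le n\delta^4\le\delta^3. \]
The same expansion over $I_u$ alone, with the first inequality of \eqref{eq:safe1}, gives $|\mu(1_Uf_u)-\mu(\pi_0)|\le\delta^3$. The rules of the game say that $\mu(1_Uf_u)\ge\delta$ and $2^{-|J_u|}\ge\delta$. Together with \eqref{eq:modelsample}, this yields
\[ \mu_{t_u}(1_Uf_u^+)\ge\delta(\delta-\delta^3-\delta^{18})-\delta^3\ge\delta^2-2\delta^3, \]
as claimed.

Since Builder wins, we obtain an injective map $V(H)\to V$ that sends edges of $H$ to edges of $G'$. An edge of $H^+$ outside $H$ is sent to a pair $x,y$ with $z_y(x)=1$. A non-edge $uv$ of $H^+$ is sent to a pair carrying the forbidden types $(t_u,t_v)$. Neither kind of pair is an edge of $G$, so the copy is induced in $G$.
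\end{proof}

\section{Applications}\label{sec:applications}

To apply Theorem~\ref{thm:main} we need a scattering and a strategy for Builder. We start by turning a sketch into a scattering. Each type will be a list of linear forms in one shared random vector, as in linear schemes for conditional disclosure of secrets~\cite{GIKM}.

\begin{lem}\label{lem:scatter}
Suppose that $H^+$ has $n\ge2$ vertices and a $c$-sketch. For every even $h\ge2^{11}c^2\ln n$, it has a $\frac1{64c}$-scattering on a set $T$ with $2^h\le|T|\le(96c)^{4ch}$.
\end{lem}

\begin{proof}
Fix a prime $p$ with $48c\le p\le96c$, and for $x\in\F_p$ put $e_x=(1,x)\in\F_p^2$. Take the direct sum of one copy of $\F_p^2\otimes\F_p^2$ for each ordered pair $(i,j)\in[c]^2$ with $i\not\sim j$. For $i\in[c]$ and $x\in\F_p$, let $W_{i,x}$ be spanned by $e_x\otimes\F_p^2$ in every summand $(i,j)$, together with $\F_p^2\otimes e_x$ in every summand $(j,i)$. Then $\dim W_{i,x}\le4c$, and for $x\ne x'$ we have
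\begin{equation}\label{eq:gadget}
\dim(W_{i,x}\cap W_{j,x'})=\begin{cases}0&\text{if }i\sim j,\\2&\text{if }i\not\sim j.\end{cases}
\end{equation}
This can be checked summand by summand. If $i\ne j$, only $(i,j)$ and $(j,i)$ can contribute, and each gives one dimension when present. If $i=j$, the summands $(i,l)$ and $(l,i)$ with $l\ne i$ contribute nothing, as $e_x$ and $e_{x'}$ are independent. In the summand $(i,i)$, when present, we intersect two distinct hyperplanes of a $4$-dimensional space.

Sample $\lambda$ from the sketch, choose $x_v\in\F_p$ independently and uniformly, and give each vertex $v$ the space $W_{\lambda(v),x_v}$. By \eqref{eq:gadget}, the expected dimension of the intersection of two of these spaces is at most $\frac23+\frac{4c}p\le\frac34$ for an edge. For a non-edge it is at least $\frac43(1-\frac1p)\ge\frac54$.

Take the direct sum of $h$ independent repetitions. By Hoeffding's inequality, for a given pair a deviation of $h/8$ in a given direction has probability at most $\exp(-h/(512c^2))\le n^{-4}$. So there are subspaces $W_v$ of a common space such that, for distinct $u,v$,
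\[ \dim(W_u\cap W_v)\le7h/8\ \text{ if }uv\in E(H^+),\qquad\dim(W_u\cap W_v)\ge9h/8\ \text{ otherwise.} \]
Adding new directions private to each vertex, we may assume that every $W_v$ has dimension $b=4ch$.

Put $m=b-h/2$, and for each $v$ choose $m$ independent uniform vectors in $W_v$. A fixed non-trivial linear combination of the vectors of one vertex vanishes with probability $p^{-b}$. One that involves both ends of an edge vanishes with probability at most $p^{7h/8-2b}$. The expected number of vanishing combinations of these two kinds is at most $np^{-h/2}+n^2p^{-h/8}<1$. So we can fix vectors for which there are none.

Let $T=\F_p^m$. Take a uniformly random linear functional on the ambient space, and let $t_v$ list its values on the $m$ vectors of $v$. By linear independence each $t_v$ is uniform, and $t_u,t_v$ are independent if $uv$ is an edge. If $uv$ is a non-edge, then the $2m$ vectors span at most $2b-9h/8=2m-h/8$ dimensions. Hence $(t_u,t_v)$ takes at most $p^{-h/8}|T|^2$ values. Let $F$ consist of these values over all ordered non-edges. It is symmetric, and
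\[ |F|\le n^2p^{-h/8}|T|^2\le p^{-h/16}|T|^2\le|T|^{2-1/(64c)}.\qedhere \]
\end{proof}

Builder's strategies are versions of known embedding arguments. In case (a) we use the clique method of Dragani\'c and Sudakov~\cite{DS}. In case (b) we use a counting form of dependent random choice for degenerate graphs (compare \cite{AKS,FS2}). We give the short proofs in the form that we need.

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Take $\gamma$ and $N_0$ from Theorem~\ref{thm:main} with $\beta=1/(64c)$, and put
\[ s=\lceil16D/\gamma\rceil,\qquad q=cs,\qquad\rho=(6k)^{-2k^2q}. \]
Apply Lemma~\ref{lem:scatter} with $h=O_{c,k}(D+\log n)$ so large that $N=|T|^2\ge N_0$ and
\[ \delta=N^{-\gamma}\le\min\{\rho^{2c},(n+1)^{-8}\}. \]
Then $N\le(2^Dn)^C$ for some $C=C(c,k)$. We also have $D\le q\le\log_2(1/\delta)$ and $(N+1)^D\le N^{2D}\le\delta^{-s/8}$. Let $G$ be given by Theorem~\ref{thm:main}, and colour its edges with $k$ colours. It suffices to find a colour class on which Builder wins.

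We first show that some colour class $G'$ has at least $(\rho N)^q$ ordered $q$-cliques. By (1), in any set $S$ of size at least $\delta N$, at least $|S|/6$ vertices have at least $|S|/6$ neighbours in $S$. Start with $S=V$, pick such a vertex, and replace $S$ by its largest monochromatic neighbourhood in $S$, breaking ties by a fixed rule. As $(6k)^{-kq}\ge\delta$, we can do this $kq$ times, with at least $(6k)^{-kq}N$ choices each time. In each resulting sequence some $q$ steps use the same colour, and their vertices form a clique in that colour. There are at most $k2^{kq}$ choices of colour and steps, and at most $N^{kq-q}$ choices of the other vertices. So some colour has at least $(6k)^{-k^2q^2}N^q/(k2^{kq})\ge(\rho N)^q$ ordered $q$-cliques.

\emph{Case (a).} Given an ordered clique $W=(w_1,\dots,w_q)$ of $G'$, put $U_i=N'(w_{i+1},\dots,w_q)$ and $\U=\{U_1,\dots,U_q\}$. Builder plays in $q$ phases. At the start of phase $i$, call an unembedded vertex \emph{active} if the images of its embedded $H$-neighbours have at least $\delta N$ common $G'$-neighbours in $U_i$. Builder takes a maximal $H$-independent set of active vertices and names its members one by one, each with the set $U_i$. These moves are legal, by independence and since $D\le\log_2(1/\delta)$.

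Suppose that in some play a vertex $v$ is never embedded. In each phase in which $v$ is active, one of its $H$-neighbours is embedded, so $v$ is inactive in at least $q-D$ phases. Let $Y$ list the images of its embedded $H$-neighbours in order of embedding. All images chosen before phase $i$ are adjacent to $w_i$. Thus for at least $q-D$ values of $i$ there is an initial segment $Y_i$ of $Y$ with
\[ w_i\in U_i\cap N'(Y_i)\qquad\text{and}\qquad|U_i\cap N'(Y_i)|<\delta N. \]
We count the cliques $W$ with this property. There are at most $(N+1)^D$ lists $Y$, and at most $(n+1)^q$ ways to choose the indices $i$ and the lengths of the $Y_i$. Now choose $w_q,w_{q-1},\dots,w_1$ in this order. At each chosen index there are fewer than $\delta N$ options. So the number of such $W$ is at most
\[ (N+1)^D(n+1)^q\delta^{q-D}N^q\le\delta^{11q/16}N^q<(\rho N)^q. \]
Hence for some clique $W$ the strategy always wins.

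\emph{Case (b).} Split an ordered $q$-clique $W$ of $G'$ into consecutive blocks $W_1,\dots,W_c$ of size $s$, and put $U_i=N'(W\setminus W_i)$. Call $W$ \emph{bad} if there are $i\in[c]$ and $Y\sub N'(W_i)$ with $|Y|\le D$ and $|U_i\cap N'(Y)|<\delta N$. In that case $W_i\sub U_i\cap N'(Y)$. Choosing $i$, $Y$, the other blocks and finally $W_i$, we see that the number of bad cliques is at most
\[ c(N+1)^D\delta^sN^q\le c\,\delta^{7s/8}N^q<\delta^{s/2}N^q\le(\rho N)^q. \]
So some $W$ is not bad. Builder takes $\U=\{U_1,\dots,U_c\}$ and a proper $c$-colouring of $H$. He names the vertices in an order in which each has at most $D$ earlier $H^+$-neighbours, using $U_i$ for a vertex of colour $i$. The images of its earlier $H$-neighbours lie in $\bigcup_{j\ne i}U_j\sub N'(W_i)$. As $W$ is not bad, every move is legal and Builder wins.

For the last statement, take $H^+=H$ and let $D\ge1$ be least such that $H$ is $D$-degenerate. If $D\ge2$, then $H$ has a subgraph of minimum degree $D$, on $m\ge2$ vertices say. In a random $2$-colouring of $K_R$, the expected number of monochromatic copies of this subgraph is at most $R^m2^{1-Dm/2}$. So $r(H)\ge2^{(D-1)/2}$, which also holds for $D=1$. Since $r(H)\ge n\ge2$, we get $2^Dn\le r(H)^4$, and (b) applies.
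\end{proof}

\subsection{Hypercubes and Cartesian products}

It remains to check that products satisfy the assumptions of Theorem~\ref{thm:sketch}. Sketches for Cartesian products were found in~\cite{HWZ}, and logarithmic bounds on the density of their subgraphs appear in~\cite{CLR}. We include proofs for completeness.

\begin{lem}\label{lem:products}
For every $a\ge1$ there is $c$ such that the following holds. Let $H^+$ be an $n$-vertex induced subgraph of a Cartesian product of $a$-degenerate graphs. Then $H^+$ has a $c$-sketch, $\chi(H^+)\le c$, and $H^+$ is $\lfloor2a\log_2n\rfloor$-degenerate.
\end{lem}

\begin{proof}
Colour each factor properly with $\mathbb Z_{a+1}$. Summing over the coordinates gives a proper colouring of the product.

For the degeneracy, it suffices to show that every non-empty vertex set $X$ spans at most $a|X|\log_2|X|$ edges. We use induction, the case $|X|=1$ being trivial. Split $X$ into parts $X_z$ according to a coordinate that is not constant on $X$, and let $m$ be the largest size of a part. The edges between $X_z$ and $X_{z'}$ form a matching, which is empty unless $zz'$ is an edge of the factor. For $i\in[m]$ let $Z_i=\{z:|X_z|\ge i\}$. Then the number of edges between different parts is at most
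\[ \sum_{i=1}^m e(Z_i)\le a\sum_{i=1}^m(|Z_i|-1)=a(|X|-m). \]
All parts but a largest one have size at most $|X|/2$. So by induction there are at most $a|X|\log_2|X|-a(|X|-m)$ edges inside the parts, as required.

For the sketch, put $b=15a$ and orient each factor with out-degrees at most $a$. Give each vertex $z$ of each factor an independent uniform value $\xi(z)\in[b]$. The \emph{tag} of $z$ is the pair $(\xi(z),\{\xi(z'):z\to z'\})$. Call two tags $(x,A)$ and $(x',A')$ \emph{compatible} if $x\in A'$ or $x'\in A$. Regard the possible tags as the basis of a vector space over $\F_2$.

Place each coordinate of the product independently and uniformly into one of $b$ buckets. The label $\lambda(u)$ of a vertex $u$ records, for each bucket, the sum of the tags of the entries of $u$ in that bucket. The number of possible labels depends only on $a$. Declare two labels related if they differ in exactly one bucket, and the difference there is the sum of two distinct compatible tags.

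Suppose that $u$ and $v$ differ in exactly one coordinate. If they are adjacent, their labels are related unless the two tags coincide, which has probability at most $1/b$. If they are not adjacent, the two tags are compatible with probability at most $2a/b$.

Now suppose that $u$ and $v$ differ in at least two coordinates, and fix two of them. These share a bucket with probability $1/b$. For either one, the labels agree in its bucket with probability at most $2/b$. Indeed, after conditioning on the buckets and on all other factors, agreement prescribes the sum of the tags of the two entries $z\ne z'$. This either forces $\xi(z)=\xi(z')$ or leaves at most two values for $\xi(z)$. So the labels are related with probability at most $5/b\le1/3$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cube} and~\ref{thm:products}]
Let $H$ be as in Theorem~\ref{thm:products}, and let $H^+$ be the subgraph of the product induced by $V(H)$. By Lemma~\ref{lem:products}, case (b) of Theorem~\ref{thm:sketch} applies with $c=c(a)$ and $2^D\le n^{2a}$. This proves Theorem~\ref{thm:products}. The upper bound in Theorem~\ref{thm:cube} is the case in which every factor is a single edge. The lower bound follows from \eqref{eq:lower}, as $e(Q_d)=dn/2$.
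\end{proof}

Case (a) of Theorem~\ref{thm:sketch} also handles products with large cliques. The Hamming graph $H(d,m)$ is the product of $d$ copies of $K_m$. It is regular of degree $(m-1)d$ and has $m^d\le2^{(m-1)d}$ vertices. The sketch above works for it with $b=15$, if the tag of $z$ is just $\xi(z)$ and all tags are compatible. Together with \eqref{eq:lower}, this gives the following.

\begin{cor}
For fixed $k\ge2$ we have $\rind^k(H(d,m))=2^{\Theta(md)}$, uniformly over $d\ge1$ and $m\ge2$.
\end{cor}

\end{document}
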